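\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Sg}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Cheng's conjecture in low regularity]{Sphericity and Cheng's conjecture for strictly pseudoconvex domains in low regularity}
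\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheng conjectured that a strictly pseudoconvex domain whose Bergman metric is K\"ahler--Einstein is biholomorphic to the ball. For $C^\infty$ boundaries this is a theorem of Fu--Wong, Nemirovski--Shafikov and Huang--Xiao, who detect the sphericity of the boundary in Fefferman's expansion of the Bergman kernel.

We prove the conjecture in every dimension for boundaries of class $C^2$, where neither that expansion nor the pointwise CR curvature is available. It is enough to assume that the scalar curvature is constant. The proof rests on a moment identity for Bergman's representative coordinates and on their injectivity near the boundary. Together these force the metric to approach constant holomorphic curvature so fast that it must have constant holomorphic curvature everywhere.
\end{abstract}

\maketitle

\section{Introduction}

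Let $\Om\subset\C^N$, $N\ge2$, be a bounded strictly pseudoconvex domain with Bergman kernel $K(z,p)$ and Bergman metric $g_{i\bar j}=\p_i\p_{\bar j}\log K(z,z)$. The domain also carries the complete K\"ahler--Einstein metric of Cheng and Yau \cite{CY}, and on the unit ball $\B$ the two metrics are proportional. Cheng \cite{Ch} conjectured in 1979 that this property characterizes the ball. For boundaries of class $C^\infty$ the conjecture was proved by Fu--Wong \cite{FW} and Nemirovski--Shafikov \cite{NS} when $N=2$, and by Huang--Xiao \cite{HX} when $N\ge3$. Later work treats several classes of weakly pseudoconvex domains with smooth or real-analytic boundary \cite{SX,HHL,Yuan}, and reduces the case of constant scalar curvature to the Einstein case \cite{Sha1,LL,EG}.

The known proofs reach the ball by showing first that $\p\Om$ is \emph{spherical}, that is, locally CR-equivalent to the sphere. The Einstein equation is substituted into Fefferman's expansion \cite{Fe} of $K$, and the vanishing of the Cartan--Chern--Moser curvature \cite{CM} is read off from the coefficients. Merely writing down this curvature takes four derivatives of a defining function, and six when $N=2$. The conjecture itself makes sense with two.

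Kossovskiy and Zaitsev \cite{KZ} drew attention to the gap between theorems that characterize the ball by sphericity and the tools available for a $C^2$ boundary. In $\C^2$ they obtained a sphericity criterion in the class $C^k$, $k>7/2$, and a sufficient condition for $k\ge2$. Their conditions require additional regularity of certain functions built from the defining function, and the Einstein equation does not visibly provide it. To our knowledge the following question has been unanswered in every dimension $N\geq 2$.

\medskip
\noindent{\bf Problem.} Let $\p\Om$ be strictly pseudoconvex of class $C^2$, and let the Bergman metric be K\"ahler--Einstein. Is $\p\Om$ spherical, and is $\Om$ biholomorphic to the ball?
\medskip

The purpose of this paper is to answer both questions.

\begin{theorem}\label{main}
Let $\Om\subset\C^N$, $N\ge2$, be a bounded strictly pseudoconvex domain with boundary of class $C^2$. The following are equivalent:
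\begin{enumerate}
\item[(i)] the Bergman metric of $\Om$ has constant scalar curvature;
\item[(ii)] the Bergman metric of $\Om$ is K\"ahler--Einstein;
\item[(iii)] $\Om$ is biholomorphic to the unit ball.
\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(ii) is due to Sha \cite{Sha1}; the new assertion is (ii)$\Rightarrow$(iii). As in \cite{KZ}, a hypersurface of low regularity is called spherical if it is locally CR-homeomorphic to the sphere.

\begin{corollary}\label{cor}
Let $\Om$ be as in Theorem~\ref{main}. If its Bergman metric has constant scalar curvature, or is a K\"ahler--Ricci soliton, then $\Om$ is biholomorphic to the ball and $\p\Om$ is spherical at every point.
\end{corollary}

\begin{remark}
One cannot reduce Theorem~\ref{main} to the smooth case by showing that $\p\Om$ is automatically smooth. Let $\varphi$ map a Jordan domain conformally onto the disc, and let the boundary curve be Dini-smooth of order two but not of class $C^{2,\alpha}$ for any $\alpha>0$. Then $\{|z_1|^2+|\varphi(z_2)|^2<1\}$ is a strictly pseudoconvex $C^2$ domain biholomorphic to the ball, and its boundary is of no class $C^{2,\alpha}$.
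\end{remark}

Our approach uses the Bergman representative map $F$ centred at a point $p$. We observe that, when $g$ is Einstein, the image of $F$ counted with multiplicity has \emph{the same volume and second moment as the unit ball}. The ball minimizes the second moment among sets of given volume, so the theorem would follow at once if $F$ were injective. However, $F$ is a priori only meromorphic. We prove that for $p$ near $\p\Om$ it is injective on a one-sided neighbourhood of fixed size, all the way to the boundary. The rest of $\Om$ contributes little to the moments, and a comparison of \emph{fourth} moments turns this into a curvature estimate.

To state the estimate, let $\Gamma^a_{ij}$ be the Christoffel symbols of $g$, and put
\begin{equation}\label{W}
W^a_{ij\bar l}=\p_{\bar l}\Gamma^a_{ij}-\frac1{N+1}\bigl(\delta^a_i\,g_{j\bar l}+\delta^a_j\,g_{i\bar l}\bigr).
\end{equation}
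Up to sign, this tensor is the difference between the curvature of $g$ and the constant holomorphic curvature tensor of the Bergman metric of $\B$.

\begin{theorem}\label{decay}
Let $\Om$ be as in Theorem~\ref{main}, with K\"ahler--Einstein Bergman metric. Then
\[
|W(p)|_g^2\le C\operatorname{dist}(p,\p\Om)^{N+7/3},\qquad p\in\Om .
\]
\end{theorem}

This estimate takes the place of the vanishing of the CR curvature. An integration by parts improves it to $W=0$, and Lu's uniformization theorem \cite{Lu} finishes the proof. Sphericity is thus obtained at the end, as a consequence.

Several ingredients have earlier sources. Representative coordinates and the description of curvature by minimum integrals go back to Bergman \cite{Be}. They are used for metrics of constant holomorphic curvature in \cite{Lu,DW,ETX}. Our use of the Einstein condition in the form \eqref{MA} follows \cite{FW}. We also need off-diagonal bounds for $K$ and its derivatives. The published regularity results known to us assume more smoothness (see \cite{Shi}; for $L^p$ bounds in the class $C^2$ see \cite{LS}), so we prove these bounds in Section~2. The proof combines scaling with the transverse vector field method of Barrett and Boas--Straube \cite{Ba,BS}. The final integrations by parts are modelled on \cite{Pr} and \cite{BE}.

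\section{The Bergman kernel near a $C^2$ boundary}

No curvature assumption is made in this section.

\subsection{Notation and scaling}
Write $\Om=\{\rho<0\}$, where $\rho$ is $C^2$ near $\overline\Om$, and is strictly plurisubharmonic with $d\rho\ne0$ near $\p\Om$. Put $\delta=-\rho$. The symbols $\lesssim$ and $\asymp$ hide constants that depend only on $\rho$ and on an exponent $\ga$. For $z,p\in\Om$ set
\begin{gather*}
\La(z,p)=\delta(z)+\delta(p)+|z-p|^2+|\p\rho(z)\cdot(z-p)|+|\p\rho(p)\cdot(z-p)|,\\
\omega(z,p)=\delta(z)\delta(p)/\La(z,p)^2\le1 .
\end{gather*}
The function $\La$ is symmetric and Lipschitz, and has the standard properties
\begin{equation}\label{vol}
\La(z,p)\lesssim\La(z,\zeta)+\La(\zeta,p),\qquad
\int_{\{\La(\cdot,z)<r\}}\delta^{-\ga}\,dV\lesssim r^{N+1-\ga}\quad(0\le\ga<1).
\end{equation}
For $z$ near $\p\Om$, let $\cN(z)$ be a polydisc centred at $z$ with radius $c\,\delta(z)$ in the complex normal direction and radii $c\,\delta(z)^{1/2}$ in the complex tangential directions. Here $c$ is small and fixed. On $\cN(z)$ we have $\delta\asymp\delta(z)$ and $\La(\cdot,p)\asymp\La(z,p)$. The mean value inequality on $\cN(z)$ gives
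\begin{equation}\label{diag}
K(z,z)\lesssim\delta(z)^{-N-1}.
\end{equation}

For $a\in\Om$ near $\p\Om$ consider the Levi polynomial
\[
\psi_a(\zeta)=\delta(a)-\sum\rho_j(a)(\zeta_j-a_j)-\tfrac12\sum\rho_{jl}(a)(\zeta_j-a_j)(\zeta_l-a_l).
\]
Taylor's formula gives, uniformly in $a$,
\begin{equation}\label{taylor}
2\re\psi_a(\zeta)=\delta(a)+\delta(\zeta)+\sum\rho_{j\bar l}(a)(\zeta_j-a_j)\overline{(\zeta_l-a_l)}+o(|\zeta-a|^2).
\end{equation}
We use the usual global support functions. These are functions $\Psi_a$, holomorphic near $\overline\Om$ and bounded in $C^2(\overline\Om)$, such that
\begin{equation}\label{support}
|\Psi_a|\asymp\La(\cdot,a)\ \text{ on }\Om,\qquad \Psi_a=\psi_a+O(\psi_a^2)\ \text{ near }a.
\end{equation}
To construct them, patch $\psi_a$ with $|\zeta-a|^2$ away from $a$ to obtain a function $\Phi$. Extend the form $\bar\p(1/\Phi)$ by zero near $a$, and solve $\bar\p v=\bar\p(1/\Phi)$ with uniform bounds on a fixed pseudoconvex neighbourhood of $\overline\Om$. Then take $\Psi_a=\Phi/(1+(C-v)\Phi)$ with $C$ large. For $a$ away from the boundary put $\Psi_a=1$. Since $\p\Psi_p(z)=-\p\rho(z)+O(\La(z,p)^{1/2})$, we have
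\begin{equation}\label{osc}
|\Psi_p(\zeta)-\Psi_p(z)|\lesssim\La(\zeta,z)+\La(\zeta,z)^{1/2}\La(z,p)^{1/2}.
\end{equation}

Let $\la\ge\delta(a)$ be small. The \emph{coordinates scaled at $a$ by $\la$} are
\[
Z'=\la^{-1/2}\ell_a(\zeta-a),\qquad Z_N=\la^{-1}\bigl(\psi_a(\zeta)-\delta(a)/2\bigr).
\]
Here $\ell_a$ is the orthogonal projection onto $\ker\p\rho(a)$, followed by an isometry of the Levi form with $\C^{N-1}$. The point $a$ becomes $(0,\delta(a)/2\la)$. By \eqref{taylor} and the uniform continuity of the second derivatives of $\rho$,
\begin{equation}\label{scale}
\delta/\la\longrightarrow\delta_0:=2\re Z_N-|Z'|^2\quad\text{in }C^2_{\rm loc}(\C^N)\quad\text{as }\la\to0,
\end{equation}
uniformly in $a$. The limit domain $\Sg=\{\delta_0>0\}$ is biholomorphic to $\B$, and
\[
K_\Sg(Z,P)=\frac{N!}{\pi^N}\,\bigl(Z_N+\bar P_N-Z'\cdot\bar P'\bigr)^{-N-1}.
\]

Let $J_\rho$ be $|\p\rho|^2$ times the determinant of the Levi form on $\ker\p\rho$. H\"ormander's theorem \cite[Theorem~3.5.1]{Ho}, valid for $C^2$ boundaries, states that
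\begin{equation}\label{hor}
\delta(z)^{N+1}K(z,z)=\frac{N!}{\pi^N}J_\rho(z)+o(1),\qquad z\to\p\Om.
\end{equation}
We recall its classical consequences.

\begin{lemma}\label{classical}
As $\la\to0$, the Bergman kernel, transformed to scaled coordinates, converges to $K_\Sg$ locally uniformly on $\Sg\times\Sg$. As $z\to\p\Om$,
\begin{equation}\label{asy}
g=(N+1+o(1))\,\p\bar\p\log(1/\delta),\qquad
\bigl|\p\log K(z,z)+(N+1)\p\log\delta\bigr|_g\to0 .
\end{equation}
Moreover, $\det g/K(z,z)\to c_N:=(N+1)^N\pi^N/N!$, and the scalar curvature tends to $-N$. The Euclidean Christoffel symbols, viewed as a tensor, satisfy $|\Gamma|_g\lesssim1$.
\end{lemma}

\begin{proof}
The Jacobian of the scaled coordinates is a constant of squared modulus $\la^{-N-1}J_\rho(a)$ times a holomorphic function that tends to $1$ locally uniformly. Thus \eqref{hor} gives convergence on the diagonal. The Cauchy--Schwarz inequality and Montel's theorem extend it off the diagonal, because a sesquiholomorphic function is determined by its diagonal values. The other assertions follow on scaling at $z$ by $\delta(z)$ and using \eqref{scale}. For the last one, the Christoffel symbols in the two coordinate systems differ by $\pm\la^{-1}\sum\rho_{jl}(z)\,d\zeta_j\otimes d\zeta_l\otimes\p_{Z_N}$, which has bounded $g$-norm.
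\end{proof}

In particular $g$ is complete, and
\begin{equation}\label{metric}
|V|_g^2\asymp|V|^2/\delta+|\p\rho\cdot V|^2/\delta^2 .
\end{equation}

\subsection{Estimates off the diagonal}

\begin{proposition}\label{kernel}
Let $0<\ga<1/2$ and $a,b\in\{0,1\}$. For all $z,p\in\Om$, with $\La=\La(z,p)$,
\[
|\nabla_z^a\nabla_{\bar p}^bK(z,p)|\lesssim\La^{-N-1-a-b}\Bigl(\frac{\La}{\delta(z)}\Bigr)^{a\ga}\Bigl(\frac{\La}{\delta(p)}\Bigr)^{b\ga}.
\]
\end{proposition}

\begin{proof}
\emph{Step I: reduction to smooth domains.} Choose smooth functions $\rho_\nu\ge\rho$ converging to $\rho$ in $C^2$. The domains $\{\rho_\nu<0\}$ exhaust $\Om$, so their Bergman kernels converge locally uniformly to $K$ \cite{Ra}. The second derivatives of the $\rho_\nu$ are equicontinuous, so \eqref{vol}--\eqref{scale} hold uniformly in $\nu$. It suffices to prove the estimate on these domains with a constant independent of $\nu$, and we drop the index. By Kerzman's theorem \cite{Ke}, $K$ is now smooth on $\overline\Om\times\Om$. This guarantees that the suprema below are finite. For fixed $p$ put
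\[
\|f\|_s=\sup_{z\in\Om}\La(z,p)^s\,\omega(z,p)^\ga\,|f(z)|.
\]

\smallskip
\emph{Step II: gain of a derivative.} Let $f$ be a $\bar p$-derivative of order $b\in\{0,1\}$ of $K(\cdot,p)$, and let $s=N+1+b$. We claim that
\begin{equation}\label{gain}
\|\nabla f\|_{s+1}\lesssim\|f\|_s+1 .
\end{equation}
Suppose not. Then along a sequence of data $(\nu,p,f)$ the number $M=\|\nabla f\|_{s+1}$ satisfies $\|f\|_s+1=o(M)$. Choose $z$ with $|\nabla f(z)|\ge\sigma/2$, where
\[
\sigma=ML^{-s-1}\omega(z,p)^{-\ga},\qquad L=\La(z,p),
\]
and put $\la=\delta(z)$. Cauchy's estimate on a ball of radius $c\la$ gives $M\lesssim\|f\|_sL/\la$. Hence $\la/L\to0$.

Choose unitary coordinates in which all $|\p_j\rho(z)|$ are equal, and number them so that $|\p_1f(z)|\gtrsim\sigma$. Let $V=\{\La(\cdot,z)<c_1L\}$, with $c_1$ so small that $|\p_1\rho|\asymp1$ and $\La(\cdot,p)\asymp L$ on $V$. On $V$ we have
\begin{equation}\label{onV}
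|\nabla f|\lesssim\sigma(\la/\delta)^\ga,\qquad |f|\le o(1)\,\sigma L\,(\la/\delta)^\ga .
\end{equation}
Let $\chi$ be a Lipschitz cutoff supported in $V$, with $\chi=1$ where $\La(\cdot,z)<c_1L/2$ and $|\nabla\chi|\lesssim1/L$. Put
\[
h=\Psi_z^{-N-1},\qquad q=\Psi_p/\Psi_p(z).
\]
Then $|q|\asymp\La(\cdot,p)/L$ and $|\nabla q|\lesssim1/L$. Summing \eqref{vol} over dyadic shells gives
\begin{equation}\label{tail}
\int_{\{\La(\cdot,z)\ge R\la\}}|h|(\la/\delta)^\ga\,dV\lesssim R^{-\ga},\qquad R\ge1,
\end{equation}
and for $R=1$ the domain of integration is all of $\Om$.

By the reproducing property, $\int q\,\p_1h\,\bar f\,dV$ is a derivative of order $b$ of $q\,\p_1h$ at $p$. It is therefore $O(L^{-s-1})=o(\sigma)$. Where $\chi\ne1$ we have $\La(\cdot,z)\gtrsim L+\La(\cdot,p)$. Decomposing into dyadic shells $\La(\cdot,p)\asymp r$ and using $1-b+\ga>0$, we get
\begin{align*}
\int(1-\chi)|q\,\p_1h\,f|\,dV
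&\lesssim\frac{\|f\|_s}{L\,\delta(p)^\ga}\sum_r\frac{r^{1-b+\ga}}{(r+L)^{N+2}}\\
&\lesssim\|f\|_s\,L^{-s-1}\bigl(L/\delta(p)\bigr)^\ga=o(\sigma).
\end{align*}
Thus $\int\chi q\bar f\,\p_1h\,dV=o(\sigma)$.

The function $\alpha=\p_1\rho/\overline{\p_1\rho}$ is unimodular on $V$ and has bounded gradient there. The field $\p_1-\alpha\p_{\bar1}$ is tangent to the boundary and acts on $h$ as $\p_1$. Integration by parts produces no boundary term, and gives
\[
\int\chi q\bar f\,\p_1h\,dV=\int\alpha\chi q\,h\,\overline{\p_1f}\,dV+O\Bigl(\frac1L\int_V|hf|\,dV\Bigr).
\]
The error is $o(\sigma)$ by \eqref{onV} and \eqref{tail}. Hence
\begin{equation}\label{orth}
\int\alpha\chi q\,h\,\overline{\p_1f/\sigma}\,dV\to0 .
\end{equation}

Now scale at $z$ by $\la$, so that $z$ becomes $Z_0=(0,1/2)$. Along a subsequence, $\p_1f/\sigma$ converges to a holomorphic function $v$ on $\Sg$ with $|v|\lesssim\delta_0^{-\ga}$ and $v(Z_0)\ne0$. The factors $\chi$, $\alpha/\alpha(z)$ and $q$ tend to $1$; for $q$ this follows from \eqref{osc}. The measure $h\,dV$ tends to a nonzero multiple of $K_\Sg(Z,Z_0)\,dV(Z)$.

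We may pass to the limit in \eqref{orth}. Indeed, \eqref{tail} controls the tails, and on bounded sets the integrand is bounded in $L^2$ because $2\ga<1$. We obtain
\[
\int_\Sg K_\Sg(Z_0,Z)\,v(Z)\,dV(Z)=0 .
\]
But this integral equals $v(Z_0)$. To see this, apply the reproducing formula to the square integrable function $(1+tZ_N)^{-N-2}v$ and let $t\downarrow0$, using dominated convergence. This contradiction proves \eqref{gain}.

\smallskip
\emph{Step III: the bound for $K$.} If $\delta(z)/\La$ is small, move $z$ a distance $c\La$ along the inner normal, to a point $z^*$. At distance $\tau$ along this segment we have $\delta\asymp\delta(z)+\tau$ and $\La(\cdot,p)\asymp\La$. If $\delta(z)/\La$ is not small, put $z^*=z$. In both cases $\delta(z^*)\asymp\La$.

For $t>0$ let $A_t<\infty$ be the supremum of $\La^{N+1}\omega^\ga|K(z,p)|$ over all pairs with $\delta(p)\ge t$. By symmetry we may restrict to pairs with $\delta(z)\le\delta(p)$. Let $\kappa>0$ be small. If $\delta(z)\ge\kappa\La$, the quantity is at most $C_\kappa$, by \eqref{diag} and Cauchy--Schwarz. Otherwise, integrating \eqref{gain} from $z$ to $z^*$ gives
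\[
|K(z,p)|\lesssim(A_t+1)\,\La^{-N-1}\bigl(\La/\delta(p)\bigr)^\ga .
\]
Therefore $A_t\le C_\kappa+C\kappa^\ga(A_t+1)$. Fixing $\kappa$ small, we find that $A_t$ is bounded independently of $t$ and $\nu$.

\smallskip
\emph{Step IV: conclusion.} Step III and \eqref{gain} give $\|\nabla_zK\|_{N+2}\lesssim1$. By symmetry $\|\nabla_{\bar p}K\|_{N+2}\lesssim1$. Then \eqref{gain} with $b=1$ gives the proposition for $a=b=1$. Integrating this estimate from $z$ to $z^*$, and using the bound for $\nabla_{\bar p}K$ at $(z^*,p)$, gives the case $(a,b)=(0,1)$. The case $(1,0)$ follows by symmetry. Finally, integrate these two estimates from $(z,p)$ to $(z^*,p)$ and then to $(z^*,p^*)$. There $\omega\asymp1$ and Step III applies, which gives the case $(0,0)$.
\end{proof}

\section{Representative coordinates for an Einstein Bergman metric}

From now on $g$ is assumed to have constant scalar curvature. That curvature equals $-N-\Delta_g\log(\det g/K)$. By Lemma~\ref{classical}, the function $\log(\det g/K)$ is therefore harmonic with boundary value $\log c_N$. The maximum principle gives
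\begin{equation}\label{MA}
\det g=c_NK(z,z),
\end{equation}
so $g$ is Einstein. This is Sha's argument \cite{Sha1}. Clearing denominators and polarizing, we obtain
\begin{equation}\label{pol}
\det\bigl(\p_{z_i}\p_{\bar p_l}\log K(z,p)\bigr)=c_NK(z,p)\qquad\text{wherever }K(z,p)\ne0.
\end{equation}

\subsection{The moment identity}
Fix $p\in\Om$ and a $g$-orthonormal basis $E_1,\dots,E_N$ of $T^{1,0}_p\Om$. With $\bar E_j$ acting on the second variable, define
\begin{gather*}
k(z)=\frac{K(z,p)}{\sqrt{K(p,p)}},\qquad X_j(z)=\frac{\bar E_j\log K(z,p)}{\sqrt{N+1}},\\
\xi=-X(p),\qquad F=\xi+X .
\end{gather*}
The meromorphic map $F$ is the \emph{representative map} centred at $p$. By the reproducing property, the functions
\begin{equation}\label{onb}
k,\ \sqrt{N+1}\,kF_1,\ \dots,\ \sqrt{N+1}\,kF_N
\end{equation}
are holomorphic and orthonormal in the Bergman space $A^2(\Om)$. Their orthogonal complement consists of the functions whose value and first derivatives vanish at $p$.

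Let $m$ be Lebesgue measure on $\C^N$ normalized by $m(\B)=1$, and put $d\mu=|k|^2dV$. Equations \eqref{MA} and \eqref{pol} give
\[
|\det F'|^2=c_N(N+1)^{-N}|k|^2=\frac{\pi^N}{N!}\,|k|^2 .
\]
Thus $F$ is locally biholomorphic on $\{k\ne0\}$, and $F^*m=\mu$. The orthonormality of \eqref{onb} gives
\begin{equation}\label{moments}
\mu(\Om)=1,\qquad \int_\Om|F|^2d\mu=\frac N{N+1}=\int_\B|w|^2dm .
\end{equation}
Suppose that $F$ is holomorphic and injective on an open set $G\subset\Om$. Since $1-|w|^2$ is positive exactly on $\B$, \eqref{moments} yields the \emph{moment identity}
\begin{equation}\label{moment}
\cD(G):=\int_{F(G)\triangle\B}\bigl|1-|w|^2\bigr|\,dm=\int_{\Om\setminus G}(1-|F|^2)\,d\mu .
\end{equation}

\subsection{Injectivity up to the boundary}
On $\{k\ne0\}$ define a positive function $u$ and a holomorphic vector field $Y$ by
\[
u(z)=\bigl(|k(z)|^2/K(z,z)\bigr)^{1/(N+1)},\qquad YF=F .
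\]
These objects are biholomorphically invariant, and so is $F$ up to a unitary map. For the ball, and hence for $\Sg$, the map $F$ is a biholomorphism onto $\B$ and
\begin{equation}\label{model}
|F|^2=1-u,\qquad Yu=u-1 .
\end{equation}
The next lemma says that these identities persist asymptotically, even when $z$ and $p$ are very far apart in the metric $g$.

\begin{lemma}\label{asym}
If $\La(z,p)$ is small enough, then $K(z,p)\ne0$ and, at the point $z$,
\[
u\asymp\omega(z,p),\qquad |dF|_g\lesssim u^{1/2},\qquad |Y|_g\lesssim1/u .
\]
Moreover, $|F|^2=1-u+o(1)$ and $Yu=u-1+o(1)$ uniformly as $\La(z,p)\to0$.
\end{lemma}

\begin{proof}
It suffices to verify the assertions along a subsequence of an arbitrary sequence of pairs with $\la:=\La(z,p)\to0$. Scale at $p$ by $\la$. Denote the two points by $Z,P$, the transformed kernel by $\tilde K$, and $\delta/\la$ by $\tilde\delta$. We may assume that $Z\to Z_\infty$ and $P\to P_\infty$ in $\overline\Sg$. Since $|\psi_p(z)|\asymp\la$, the kernel $K_\Sg$ is regular and nonzero at $(Z_\infty,P_\infty)$.

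Put $x=\tilde\delta(Z)$ and $y=\tilde\delta(P)$, so that $xy=\omega(z,p)$. Consider the constant coefficient operators
\[
L_0=1,\qquad L_i=\p_{Z_i}-\frac{\p_{Z_i}\tilde\delta(Z)}{\p_{Z_N}\tilde\delta(Z)}\,\p_{Z_N}\quad(1\le i<N),\qquad L_N=x^{1/2}\p_{Z_N},
\]
and the analogous operators $L'_l$ at $P$. Their coefficients converge, by \eqref{scale}.

We claim that each $L_i\bar L'_l\tilde K(Z,P)$, $0\le i,l\le N$, converges to the corresponding derivative of $K_\Sg$ at $(Z_\infty,P_\infty)$. For $0\le t,s\le1$ put
\[
Z^t=Z+(0,t),\qquad P^s=P+(0,s),\qquad \phi(t,s)=L_i\bar L'_l\tilde K(Z^t,P^s).
\]
The complex disc of radius $c\sqrt t$ through $Z^t$ in the direction $L_i$, $i\ge1$, lies in $\{\tilde\delta\asymp x+t\}$. The same holds at $P^s$, with $y+s$. On products of such discs $\La\asymp\la$. The vector $\p_{Z_N}$ has length $O(\la)$ in the original coordinates. So on these products Proposition~\ref{kernel} gives
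\[
|\p_{Z_N}^a\p_{\bar P_N}^b\tilde K|\lesssim t^{-a\ga}s^{-b\ga},\qquad a,b\in\{0,1\}.
\]
By Cauchy's estimates,
\[
|\p_t\p_s\phi|\lesssim(ts)^{-1/2-\ga},\qquad|\p_t\phi(t,1)|\lesssim t^{-1/2-\ga},\qquad|\p_s\phi(1,s)|\lesssim s^{-1/2-\ga}.
\]
These bounds are integrable, so the functions $\phi$ are equicontinuous on $[0,1]^2$. By Lemma~\ref{classical} they converge on $(0,1]^2$ to the corresponding function for $\Sg$. The claim follows. In particular $\tilde K(Z,P)$ has a nonzero limit, and the matrix $A=(L_i\bar L'_l\log\tilde K(Z,P))_{1\le i,l\le N}$ converges.

By \eqref{scale}, \eqref{hor} and \eqref{asy}, the vectors $x^{1/2}L_i$, $1\le i\le N$, are asymptotically $g$-orthogonal with squared length $N+1$. The same formulas give
\[
x^{N+1}\tilde K(Z,Z)\to N!/\pi^N,\qquad x^{1/2}L_i\log\tilde K(Z,Z)\to-(N+1)\delta_{iN}.
\]
Analogous statements hold at $P$. It follows that $u/(xy)$ has a positive limit and that each $x^{1/2}L_i\log u$ converges. Up to a constant matrix that is asymptotically unitary, $F$ equals the vector $\hat F$ with components
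\[
\hat F_l=\frac{y^{1/2}}{N+1}\Bigl(\bar L'_l\log\tilde K(Z,P)-\bar L'_l\log\tilde K(P,P)\Bigr),
\]
and this vector converges. Also $x^{1/2}L_i\hat F_l=(xy)^{1/2}A_{il}/(N+1)$, which gives the bound for $dF$.

Finally, \eqref{pol} gives $\det A=(xy)^{1/2}c_N\tilde K(Z,P)$. Write $Y=\sum Y^ix^{1/2}L_i$ and solve $Y\hat F=\hat F$ by Cramer's rule. In row vector notation,
\[
xy\,(Y^1,\dots,Y^N)=\frac{(N+1)\,\hat F\operatorname{adj}A}{c_N\tilde K(Z,P)} .
\]
The right side converges. This bounds $u|Y|_g$, and shows that
\[
Yu=\frac u{xy}\sum_i(xyY^i)(x^{1/2}L_i\log u)
\]
converges. The same formulas hold for $\Sg$ itself along any interior points tending to $(Z_\infty,P_\infty)$, and all their ingredients have the same limits. Hence \eqref{model} holds in the limit.
\end{proof}

\begin{proposition}\label{inj}
There is $\la_0>0$ such that the following holds for all $p$ close enough to $\p\Om$, with $U=\{\La(\cdot,p)<\la_0\}$.
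\begin{enumerate}
\item[(i)] For $z\in U$, the solution of $\dot z=-Y(z)$, $z(0)=z$, exists for all $t\ge0$. It satisfies $F(z(t))=e^{-t}F(z)$ and $\La(z(t),p)\lesssim\La(z,p)$.
\item[(ii)] Along this solution, $\dot u\ge1/2$ whenever $u\le1/2$.
\item[(iii)] If $z,z'\in U$ and $F(z')=e^{-t}F(z)$ with $t\ge0$, then $z'=z(t)$.
\end{enumerate}
In particular, $F$ is holomorphic and injective on $U$, and $|F|\le2$ there.
\end{proposition}

\begin{proof}
Choose $\la_1$ so that Lemma~\ref{asym} holds on $U_1=\{\La(\cdot,p)<\la_1\}$ with both errors $o(1)$ at most $1/4$. In $U_1$ we have $|F|\le2$ and $\dot u=-2\re Yu\ge2(1-u)-1/2$, which gives (ii).

On $Q=\{z\in U_1:u\ge1/2\}$ we have $\omega\asymp1$, so $\delta(z)\asymp\La(z,p)\asymp\delta(p)$. For small $\delta(p)$, the set $Q$ is therefore compact in $U_1$, and it is forward invariant by (ii). After scaling at $p$ by $\delta(p)$, it lies in a fixed compact subset of $\Sg$. By Lemma~\ref{classical}, $F$ converges locally uniformly, up to unitary maps, to a biholomorphism $\Sg\to\B$. So $F$ is injective on $Q$ when $\delta(p)$ is small.

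We next show that a trajectory cannot escape before it reaches $Q$. By \eqref{metric},
\[
|d\log\La(\cdot,p)|_g\lesssim\bigl(\delta/\La(\cdot,p)\bigr)^{1/2}.
\]
Suppose the trajectory stays in $U_1\cap\{u\le1/2\}$ for $0\le t\le T$. Let $\La(t):=\La(z(t),p)$ attain its maximum over $[0,T]$ at $t_1$, and write $u(t),\omega(t)$ similarly. For $t\le t_1$,
\[
\frac{\delta(z(t))}{\La(t)}=\frac{\omega(t)\La(t)}{\delta(p)}\le\frac{\omega(t)\La(t_1)}{\delta(p)}\le\frac{\omega(t)}{\omega(t_1)}\lesssim\frac{u(t)}{u(t_1)} .
\]
Using $|Y|_g\lesssim1/u$ and $\dot u\ge1/2$, we obtain
\[
\log\frac{\La(t_1)}{\La(0)}\lesssim\int_0^{t_1}\frac{dt}{\sqrt{u(t)u(t_1)}}\le2\int_0^{u(t_1)}\frac{ds}{\sqrt{s\,u(t_1)}}=4 .
\]
Thus $\La(t)\le C\La(0)$. Take $\la_0=\la_1/(2C)$. Since $u$ increases, a trajectory starting in $U$ remains in a compact subset of $U_1$ and enters $Q$ by time $1$. This proves (i).

In (iii), the trajectories $s\mapsto z(t+s)$ and $s\mapsto z'(s)$ have the same image under $F$. For $s\ge1$ both lie in $Q$, where $F$ is injective, so they coincide. By uniqueness for ordinary differential equations they coincide at $s=0$.
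\end{proof}

\section{Decay of the curvature}

In this section we prove Theorem~\ref{decay}. Let $p$ be close to $\p\Om$, write $\La=\La(\cdot,p)$, and put
\[
\eps=\delta(p),\qquad h=\eps^{\frac{N+1}{N+2}},\qquad\eta=\eps^{2/3},\qquad\ga=\frac1{12N}.
\]
These choices ensure that
\begin{equation}\label{exps}
\eps^{1-2\ga}\le h\le h\eps^{-N\ga}\le\eta,\qquad\eps^{3/2-3\ga}\le\eta^2 .
\end{equation}
We have $|E_j|\lesssim\eps^{1/2}$ by \eqref{metric}, and $|\xi|\lesssim1$ by \eqref{asy}. Proposition~\ref{kernel} gives, on all of $\Om$,
\begin{equation}\label{kX}
|k|\lesssim\eps^{\frac{N+1}2}\La^{-N-1},\qquad|kX|\lesssim\eps^{\frac{N+1}2}\,\eps^{\frac12-\ga}\La^{-N-2}.
\end{equation}
On $U$ the first bound is two-sided, because $u\asymp\omega$. The moment identity \eqref{moment} now gives
\begin{equation}\label{DU}
\cD(U)\lesssim\eps^{N+1}=h^{N+2}.
\end{equation}

\subsection{The image is close to the ball}

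\begin{lemma}\label{close}
There is a fixed $\la'\in(0,\la_0)$ such that, on $U'=\{\La<\la'\}$, we have $|F|^2\le1+Ch$ everywhere, and $\bigl|1-|F|^2\bigr|\lesssim h$ wherever $u\le h$.
\end{lemma}

\begin{proof}
Let $z\in U'$ and $u(z)\le h$. By Proposition~\ref{inj}, the trajectory of $z$ reaches a point $z_1$ with $u(z_1)=h$ at a time $t\le2h$. If $\la'$ is small, then $\cN=\cN(z_1)$ lies in $U$. On $\cN$, Lemma~\ref{asym} gives
\[
h\lesssim u\le C_1h,\qquad|F-F(z_1)|\lesssim h^{1/2},\qquad|k|^2=u^{N+1}K\asymp h^{N+1}/\operatorname{vol}(\cN).
\]

Put $\tau=3C_1h$. The set $e^\tau F(\cN)$ is disjoint from $F(U)$. Otherwise, by Proposition~\ref{inj}(iii), a point of $\cN$ would be reached at time $\tau$ by a trajectory from $U$. At that point (ii) would give $u\ge\tau/2>C_1h$, which is impossible. Since also $F(\cN)\subset F(U)$, the definition of $\cD$ gives
\[
\int_\cN(|F|^2-1)_+\,d\mu\le\cD(U),\qquad\int_\cN(1-e^{2\tau}|F|^2)_+\,d\mu\le\cD(U).
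\]
By \eqref{DU}, the Lebesgue average of $\bigl|1-|F|^2\bigr|$ over $\cN$ is $O(h)$. By the mean value property, the average of $|F|^2$ equals $|F(z_1)|^2$ plus the average of $|F-F(z_1)|^2$, and the latter is $O(h)$. So $|F(z_1)|^2=1+O(h)$. The same holds for $F(z)=e^tF(z_1)$.

Where $\La=\la'$ we have $u\lesssim\eps=o(h)$, and $u\to0$ at $\p\Om$. Hence $U'\cap\{u>h\}$ is relatively compact in $U'$. The maximum principle extends the upper bound for $|F|^2$ to this set.
\end{proof}

We transfer this information to the part of $\Om$ where nothing is known about injectivity. Put $\beta=\sum X_j\bar\xi_j$ and $\sigma=1-|\xi|^2$, so that
\begin{equation}\label{split}
1-|F|^2=\sigma-2\re\beta-|X|^2 .
\end{equation}

\begin{lemma}\label{far}
We have $|\sigma|\lesssim\eta$, and $|k\beta|\lesssim\eta\,\eps^{\frac{N+1}2}\La^{-N-2}$ on $\Om$.
\end{lemma}

\begin{proof}
The set $U'$ contains a Euclidean ball of fixed radius at a fixed distance from $\p\Om$. Let $z_0$ be its centre. On this ball $u\le h$ and $|X|^2\lesssim\eps^{1-2\ga}\le h$. By Lemma~\ref{close} and \eqref{split}, $2\re\beta=\sigma+O(h)$ there. Since $\beta$ is holomorphic, $|\nabla\beta(z_0)|\lesssim h$.

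Now $\beta=\sum V_l\,\p_{\bar p_l}\log K(\cdot,p)$ for some $V\in\C^N$. At $z_0$, the matrix in \eqref{pol} has entries $O(\eps^{-\ga})$ by Proposition~\ref{kernel}. Its determinant has modulus $c_N|K(z_0,p)|\asymp1$. Cramer's rule gives $|V|\lesssim h\eps^{-(N-1)\ga}$. Proposition~\ref{kernel} and \eqref{exps} then give the bound for $k\beta$. In particular $|\beta(z_0)|\lesssim\eta$, and hence $|\sigma|\lesssim\eta$.
\end{proof}

\subsection{The fourth moment}

\begin{lemma}\label{lower}
Let $f_{ab}\in A^2(\Om)$, $1\le a,b\le N$, satisfy $f_{ab}/k=F_aF_b+O(|F|^3)$ near $p$. Then, for a constant $c>0$ depending only on $N$,
\[
\sum_{a,b}\|f_{ab}\|^2_{L^2}\ge\frac N{N+2}+c\,|W(p)|_g^2 .
\]
\end{lemma}

\begin{proof}
Complete \eqref{onb} to an orthonormal basis by functions $\phi_i$, and use $w=F$ as coordinates near $p$. Then
\[
\phi_i/k=\sum q_i^{ab}w_aw_b+O(|w|^3)
\]
with symmetric matrices $q_i$. The space of symmetric matrices, with the Hilbert--Schmidt norm, has dimension $D=N(N+1)/2$. On it define $T=\sum\langle\cdot,q_i\rangle q_i$. This operator is positive definite, because every jet at $p$ is realized in $A^2(\Om)$.

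A potential for $g$ near $p$ is
\[
\log\frac{K}{|k|^2}=\log\Bigl(1+(N+1)|w|^2+\langle T(\bar w\otimes\bar w),\bar w\otimes\bar w\rangle+O(|w|^5)\Bigr).
\]
For the ball one has $T=t_0I$, where $t_0=(N+1)(N+2)/2$. Comparing fourth derivatives shows that $W(p)$ is a fixed nonzero multiple of $T-t_0I$. By \eqref{MA}, $\sum_aW^a_{aj\bar l}=0$, and therefore $\tr T=Dt_0$.

If $f=\sum c_i\phi_i$ and $f/k$ has quadratic part $q=\sum c_iq_i$, then $\|f\|^2\ge\langle T^{-1}q,q\rangle$. Summing over $f=f_{ab}$ gives $\sum\|f_{ab}\|^2\ge\tr T^{-1}$. The eigenvalues $t_j$ of $T$ have mean $t_0$, so
\[
\tr T^{-1}=\frac D{t_0}+\sum_j\frac{(t_j-t_0)^2}{t_jt_0^2}\ge\frac N{N+2}+\frac{|T-t_0I|^2}{Dt_0^3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
The natural choice in Lemma~\ref{lower} is $f_{ab}=kF_aF_b$, but these functions may have poles. We modify them away from $p$.

Fix a small $r>0$ and a cutoff $0\le\chi\le1$ with bounded gradient, equal to $1$ on $\{|z-p|\le r\}$ and supported in $\{|z-p|<2r\}$. We choose $r$ so that $\Om\cap\operatorname{supp}\chi\subset U'$ for all small $\eps$. Put $G=\Om\cap\{|z-p|<r\}$ and
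\[
\Theta=\xi\otimes\xi+\xi\otimes X+X\otimes\xi+\chi\,X\otimes X .
\]
Then $k\Theta$ is smooth and square integrable on $\Om$, and $\Theta=F\otimes F$ on $G$. On $\Om\setminus G$ we have $\La\asymp1$. So \eqref{kX} and Lemma~\ref{far} give there
\begin{equation}\label{out}
|k|^2\lesssim\eps^{N+1},\qquad|k\beta|^2\lesssim\eta^2\eps^{N+1},\qquad|kX|^2\lesssim\eps^{1-2\ga}\eps^{N+1}.
\end{equation}
On the part of $\Om\setminus G$ that lies in $\operatorname{supp}\chi$ we have in addition $|k|^2\asymp\eps^{N+1}$. There $|\beta|\lesssim\eta$ and $|X|^2\lesssim\eps^{1-2\ga}\le\eta$.

\smallskip
\emph{Step I: the norm of $k\Theta$.} By \eqref{moment}, \eqref{split} and \eqref{out}, we have $\cD(G)\lesssim\eta\,\eps^{N+1}$. Since $F$ is injective on $G$ and $|F|^2\le1+Ch$ there,
\begin{equation}\label{inG}
\int_G(1-|F|^2)^2d\mu\le\int_\B(1-|w|^2)^2dm+Ch\,\cD(G).
\end{equation}
On $G$ the integrand on the left equals $1-2|F|^2+|\Theta|^2$. A direct expansion gives, on all of $\{k\neq0\}$,
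\begin{multline*}
1-2|F|^2+|\Theta|^2=\sigma^2-4\sigma\re\beta-2\sigma|X|^2+2|\beta|^2\\
+2\chi\re\bigl(\beta^2+2\beta|X|^2\bigr)+\chi^2|X|^4 .
\end{multline*}
By \eqref{out} and the bounds that follow it, the $\mu$-integral of this expression over $\Om\setminus G$ is $O(\eta^2\eps^{N+1})$. Add it to \eqref{inG}. The zeroth and second moments cancel by \eqref{moments}, and $\int_\B|w|^4dm=N/(N+2)$. We obtain
\begin{equation}\label{norm}
\|k\Theta\|_{L^2}^2\le\frac N{N+2}+C\eta^2\eps^{N+1}.
\end{equation}

\smallskip
\emph{Step II: the holomorphic correction.} Use the norm
\[
\|v\|_*^2=\int_\Om|v|^2|z-p|^{-4N-8}dV,
\]
whose weight is $e^{-\varphi}$ with $\varphi$ plurisubharmonic. By H\"ormander's $L^2$ theorem \cite{Ho}, for a $\bar\p$-closed $(0,1)$-form $\alpha$ the minimal solution of $\bar\p v=\alpha$ satisfies $\|v\|_*\lesssim\|\alpha\|_*$. This solution depends linearly on $\alpha$.

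Let $v_{ab}$ be the minimal solution for $\bar\p(k\Theta_{ab})=kX_aX_b\,\bar\p\chi$. Then $v_0=\sum v_{ab}\bar\xi_a\bar\xi_b$ is the minimal solution for $k\beta^2\,\bar\p\chi$. The support of $\bar\p\chi$ is at distance at least $r$ from $p$, so
\[
\|v\|_*\lesssim\eps^{\frac{N+1}2}\eps^{1-2\ga},\qquad\|v_0\|_*\lesssim\eps^{\frac{N+1}2}\eta^2 .
\]
Each $v_{ab}$ is holomorphic near $p$, and the weight forces it to vanish there to order at least three. Thus $f_{ab}=k\Theta_{ab}-v_{ab}$ satisfies the hypothesis of Lemma~\ref{lower}.

We have $|z-p|^{2N+4}\le\La^{N+2}$. Also $|\Theta-\xi\otimes\xi|\lesssim|X|$, because $X=F-\xi$ is bounded on $U$. By \eqref{kX},
\[
|z-p|^{2N+4}|k|\lesssim\eps^{\frac{N+1}2},\qquad
|z-p|^{2N+4}\,|k(\Theta-\xi\otimes\xi)|\lesssim\eps^{\frac{N+1}2}\eps^{\frac12-\ga}.
\]
The Cauchy--Schwarz inequality now gives
\[
|\langle v,k\Theta\rangle_{L^2}|\le|\langle v_0,k\rangle_{L^2}|+|\langle v,k(\Theta-\xi\otimes\xi)\rangle_{L^2}|\lesssim\eps^{N+1}\bigl(\eta^2+\eps^{3/2-3\ga}\bigr).
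\]
Moreover $\|v\|_{L^2}^2\lesssim\|v\|_*^2\lesssim\eta^2\eps^{N+1}$. Together with \eqref{norm} and \eqref{exps}, this yields
\[
\sum\|f_{ab}\|_{L^2}^2\le\frac N{N+2}+C\eta^2\eps^{N+1}.
\]
Lemma~\ref{lower} gives $|W(p)|_g^2\lesssim\eta^2\eps^{N+1}=\eps^{N+7/3}$. For $p$ in a compact subset of $\Om$ the assertion is trivial.
\end{proof}

\section{Rigidity and sphericity}

\begin{proof}[Proof of Theorem~\ref{main}]
The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are clear. Assume (i). Then \eqref{MA} and Theorem~\ref{decay} hold, and we show that $W=0$.

Lower the upper index of $W$ and work in unitary frames. The tensor $W_{i\bar aj\bar l}$ has the symmetries of a K\"ahler curvature tensor, and it is trace-free by \eqref{MA}. The second Bianchi identity gives
\begin{equation}\label{bianchi}
\nabla_bW_{i\bar aj\bar l}=\nabla_iW_{b\bar aj\bar l},\qquad\text{and hence}\qquad\sum_l\nabla_lW_{i\bar aj\bar l}=0 .
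\end{equation}
Put $\varphi=\log K(z,z)$. By \eqref{asy}, $|\p\varphi|_g$ is bounded. Let $\chi_t=\chi_1(\delta/t)$, where $\chi_1$ is smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $|d\chi_t|_g\lesssim1$. The support of $d\chi_t$ lies in $\{t\le\delta\le2t\}$, which has $g$-volume $O(t^{-N})$.

\smallskip
\emph{The case $N\ge3$.} Put $P_{i\bar j}=\sum W_{i\bar ab\bar c}\overline{W_{j\bar ab\bar c}}$. By \eqref{bianchi} and the reality of $W$,
\[
\sum_j\nabla_jP_{i\bar j}=\sum\nabla_iW_{j\bar ab\bar c}\,\overline{W_{j\bar ab\bar c}}=\tfrac12\nabla_i|W|^2 .
\]
Since $\nabla_j\varphi_{\bar i}=\delta_{ij}$, it follows that
\[
\sum_{i,j}\nabla_j\Bigl(\bigl(P_{i\bar j}-\tfrac12|W|^2\delta_{ij}\bigr)\varphi_{\bar i}\Bigr)=\Bigl(1-\frac N2\Bigr)|W|^2 .
\]
Multiply by $\chi_t$ and integrate. By Theorem~\ref{decay},
\[
\Bigl(\frac N2-1\Bigr)\int\chi_t|W|^2dV_g\lesssim\int_{\{t\le\delta\le2t\}}|W|^2dV_g\lesssim t^{7/3}.
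\]
Letting $t\to0$ gives $W=0$.

\smallskip
\emph{The case $N=2$.} The Euclidean coordinates define a global tensor field
\[
S^a_{ij}=\Gamma^a_{ij}-\frac1{N+1}\bigl(\delta^a_i\varphi_j+\delta^a_j\varphi_i\bigr).
\]
By \eqref{W} we have $W^a_{ij\bar l}=\nabla_{\bar l}S^a_{ij}$, and by Lemma~\ref{classical} we have $|S|_g\lesssim1$. Integrating by parts and using \eqref{bianchi} and Theorem~\ref{decay}, we get
\[
\int\chi_t|W|^2dV_g\lesssim\int|d\chi_t|_g\,|S|_g\,|W|_g\,dV_g\lesssim t^{-2}\,t^{13/6}=t^{1/6}.
\]
Again $W=0$.

\smallskip
In both cases $g$ is complete and has constant holomorphic sectional curvature. Lu's theorem \cite{Lu} states that a bounded domain whose Bergman metric has these two properties is biholomorphic to the ball. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Sha \cite[Theorem~4.2]{Sha2} proved that if the Bergman metric of a bounded domain is complete and is a K\"ahler--Ricci soliton, then it is Einstein. So under either hypothesis Theorem~\ref{main} gives a biholomorphism $\Om\to\B$. A biholomorphism between bounded strictly pseudoconvex $C^2$ domains extends to a homeomorphism of the closures; see the survey \cite{Fo}. The boundary values of this map and of its inverse are CR, so $\p\Om$ is spherical at every point.
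\end{proof}

\end{document}
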